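\documentclass[]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Mt}{\widetilde{\mathcal{M}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Arg}{Arg}

\begin{document}

\title{On circle patterns and Riemann--Roch numbers}
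\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rivin's theorem determines the intersection angles of Delaunay circle patterns on the round sphere. For non-convex ideal polyhedra, and for spherical metrics whose cone angles are multiples of $2\pi$, existence and uniqueness both break down. We show that for every triangulation and every non-resonant choice of angles, the signed number of circle patterns modulo M\"obius transformations is the Euler characteristic of an explicit line bundle on the moduli space of stable rational curves. We deduce a version of Rivin's existence theorem without convexity, and a formula of Clebsch--Gordan type for prescribed cone angles.
\end{abstract}

\section{Introduction}\label{sec_1}
Let $\sG$ be a triangulation of the oriented $2$-sphere, with vertices $\sV$, edges $\sE$ and faces $\sF$, and put $n=|\sV|$. By a \emph{circle pattern} on $\sG$ we mean a placement of the vertices on the Riemann sphere in which adjacent vertices are distinct. It comes with the following data:
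\begin{itemize}
\item each $f\in\sF$ gives the round disk $D_f$ whose oriented boundary passes through the three vertices of $f$ in positive order;
\item each $e\in\sE$ gives the intersection angle $\theta_e$ of the two disks at $e$, and the exterior angle $w_e=\pi-\theta_e\in\R/2\pi\Z$.
\end{itemize}
This is the same as an ideal polyhedron in $\mathbb H^3$ with exterior dihedral angles $w_e$, which need not be convex or embedded. When all $\theta_e$ lie in $(0,\pi)$, the disks form a Delaunay pattern for a spherical conical metric with cone angles
$$
\alpha_v=\sum_{e\ni v}(\pi-\theta_e)\in2\pi\Z .
$$
See \S\ref{sec_2} for details. We also show there that the angles of any pattern have real representatives with
\begin{equation}\label{eqn_normal}
\sum_{e\ni v}w_e=2\pi\quad\text{for all }v\in\sV .
\end{equation}

For $S\subset\sV$, let $\sE(S)$ be the set of edges with both ends in $S$ and $\pa S$ the set of edges with exactly one end in $S$. We write $w(\sE(S))$ and $w(\pa S)$ for the sums of $w$ over these sets. A \emph{split} is an unordered partition $\{S,S^c\}$ of $\sV$ into two parts with at least two elements each, and we denote it by either part. The convex case is settled by a theorem of Rivin:
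\begin{theorem*}[\cite{Rivin}]
Let $\sG$ be simplicial and let $w\in(0,\pi)^\sE$ satisfy \eqref{eqn_normal}. There is a convex ideal polyhedron with exterior angles $w$ if and only if $w(\pa S)>2\pi$ for every split $S$. It is unique up to isometry.
\end{theorem*}

Bobenko and Springborn \cite{BS} obtained similar results for Euclidean and hyperbolic metrics with arbitrary cone angles. Their functional is not convex in spherical geometry. Nie \cite{Nie} recovered convexity by prescribing the total geodesic curvatures of the circles, which leaves aside the problem of prescribing the cone angles themselves (cf.\ \cite{XX}, and \cite{IPW} for vertex scaling with cone angles below $2\pi$).

When the cone angles are multiples of $2\pi$, the whole M\"obius group acts on the solutions. The smooth problem then asks for rational functions with given critical points, and these were counted by Goldberg \cite{Goldberg} and Scherbak \cite{Scherbak}. On the discrete side, Bowers and Stephenson \cite{BoSt} treated tangency packings with polynomial branching. In \cite{ACS}, the existence and uniqueness of discrete meromorphic functions is described as the main gap in the theory.

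The purpose of this paper is to count circle patterns with no assumption of convexity and no assumption on the lengths of the cycles of $\sG$. Let $\Mb_\sV$ be the moduli space of stable rational curves with marked points indexed by $\sV$. It is a smooth projective variety of dimension $n-3$, with one boundary divisor $\Delta_S$ for each split. Call $w$ \emph{non-resonant} if $w(\pa S)\notin2\pi+4\pi\Z$ whenever both $S$ and $S^c$ contain an edge. Almost every $w$ satisfying \eqref{eqn_normal} is non-resonant. A pattern is counted with the sign of the Jacobian of its angles (Definition \ref{def_signed}).

\begin{theorem}\label{thm_main}
Let $\sG$ be a triangulation of the sphere and let $w\in\R^\sE$ be non-resonant and satisfy \eqref{eqn_normal}. Then the circle patterns on $\sG$ with angles $w$ modulo $2\pi$ form a compact set modulo M\"obius transformations, and their signed number is
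$$
N(w)=\chi\big(\Mb_\sV,L_w\big),\qquad\text{where }L_w=\cO\Big(\sum_{S}\Big\lfloor\frac{w(\pa S)-2\pi}{4\pi}\Big\rfloor\Delta_S\Big).
$$
In particular, a pattern exists if $\chi(\Mb_\sV,L_w)\neq0$. For almost every $w$ there are finitely many patterns, and at least $|\chi(\Mb_\sV,L_w)|$ of them.
\end{theorem}

Rivin's inequalities thus say that the coefficients of the divisor are non-negative. By the Hirzebruch--Riemann--Roch theorem, $N(w)$ is a polynomial in these coefficients, and the polynomial depends only on $n$. A first consequence is that the positivity of the angles can be dropped from Rivin's existence theorem.

\begin{corollary}\label{cor_nonconvex}
Let $w\in\R^\sE$ be non-resonant and satisfy \eqref{eqn_normal}. If
$$
|w(\sE(S))|<\pi(|S|-1)\quad\text{for all $S\subset\sV$ with }2\leq|S|\leq n-2,
$$
then $N(w)=1$. In particular, there is an ideal polyhedron, possibly non-convex or self-intersecting, with exterior angles $w$.
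\end{corollary}

For the cone angle problem we replace \eqref{eqn_normal} by the conditions $w_e\geq0$ and $\sum_{e\ni v}w_e=2\pi m_v$. Here the $m_v$ are positive integers, and $\sum(m_v-1)$ is even, as the Riemann--Hurwitz formula requires. Put
$$
\ell(S)=\frac{w(\pa S)}{2\pi},\qquad b(S)=\sum_{v\in S}(m_v-1).
$$
Fix a set $B\subset\sV$ with $|B|\geq3$ that contains all cone points, that is, all $v$ with $m_v>1$. For $S\subset B$, let $\lambda(S)$ be the minimum of $\ell(S')$ over all $S'\subset\sV$ with $S'\cap B=S$. Call a split $S$ of $B$ \emph{short} if $\lambda(S)<1+\min\{b(S),b(B\setminus S)\}$.

\begin{theorem}\label{thm_cone}
In this setting, assume that a representative of $w$ satisfying \eqref{eqn_normal} is non-resonant.
\begin{enumerate}[label=(\roman*)]
\item If $\ell(S)<1+b(S)$ for some nonempty $S\subset\sV$ with $|S\cap B|\leq1$, then $N(w)=0$.
\item Otherwise, $N(w)$ is the Euler characteristic of the line bundle $L(m,\lambda)$ on $\Mb_B$ defined in \eqref{eqn_L}. In particular, it depends only on $m$ and $\lambda$.
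\item Suppose in case (ii) that there is a trivalent tree with leaves $B$ such that every short split is cut out by one of its edges. Then $N(w)$ is the number of labelings of the edges of the tree by positive integers such that:
\begin{itemize}
\item the edge at a leaf $v$ has label $m_v$;
\item the inner edge cutting out $S$ has label at most $\lambda(S)$;
\item the three labels at each inner vertex have odd sum and satisfy the strict triangle inequalities.
\end{itemize}
\end{enumerate}
\end{theorem}

If no split is short, the number in (iii) is the dimension of the space of $\mathrm{SL}_2$-invariants in $\bigotimes_v\mathrm{Sym}^{m_v-1}\C^2$, which is the smooth count of \cite{Scherbak}. A short split removes the components of high spin across it. Short splits that cross each other can make $N(w)$ negative (Remark \ref{remark_four}). All our counts are signed, so $N(w)=0$ does not rule out patterns, and Corollary \ref{cor_nonconvex} makes no claim of uniqueness. Cone points at the centers of the disks are not considered.

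We prove Theorem \ref{thm_main} by wall-crossing. As $w$ varies, each side of the formula jumps only when a dual cycle of $\sG$ reaches a length in $2\pi+4\pi\Z$. We show that on both sides the jump is the product of the corresponding numbers for the two triangulations obtained by pinching the cycle. The signs are controlled by the Thurston form on the space of angles (see \cite{PP}). Degrees of argument maps on half-dimensional varieties were studied by Mikhalkin \cite{Mikhalkin}. The moduli space of pointed rational curves was related to Delaunay patterns by David and Eynard \cite{DE}, and was used to count complex realizations of rigid graphs in \cite{GGS}.

\section{Circle patterns with integral cone angles}\label{sec_2}
Our triangulations have $n\geq3$ vertices and no loops. Multiple edges are allowed, since they appear in the induction. Let $\mathcal P$ be the space of circle patterns $z=(z_v)$ on $\sG$ modulo $\mathrm{PSL}_2(\C)$. It is a complex manifold of dimension $n-3$. The configurations of distinct points form an open set $\M_\sV\subset\mathcal P$, whose complement is a proper analytic subset.

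Let $e=uv$ be the common edge of the positively ordered faces $(u,v,p)$ and $(v,u,q)$. Then $w_e$ is the argument of the cross-ratio
\begin{equation}\label{eqn_X}
X_e=-\frac{z_u-z_p}{z_v-z_p}\cdot\frac{z_v-z_q}{z_u-z_q}.
\end{equation}
Each of the two faces contributes one fraction, and the three fractions contributed by any one face have product $-1$. If $z_v=\infty$ and $q_1,q_2,\dots$ are the neighbors of $v$ in positive order, then
\begin{equation}\label{eqn_link}
X_{vq_j}=d_{j-1}/d_j,\qquad\text{where }d_j=z_{q_{j+1}}-z_{q_j}.
\end{equation}
These two observations give $\prod_{e\in\sE}X_e=(-1)^n$ and $\prod_{e\ni v}X_e=1$.

From now on we measure angles in full turns and write $t=w/2\pi$. A \emph{weight} is a vector $t\in\R^\sE$ whose vertex sums $m_v=\sum_{e\ni v}t_e$ are integers with $\sum(m_v-1)$ even. We put $\ell(S)=t(\pa S)$ and $b(S)=\sum_{v\in S}(m_v-1)$, as before. Let $\T$ be the set of weights modulo $\Z^\sE$. By the two product formulas, the angles define a map
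$$
\Arg:\mathcal P\to\T .
$$
The graph $\sG$ is connected and contains a triangle, so every integer function on $\sV$ with even total is the vertex sum of a vector in $\Z^\sE$. Hence every point of $\T$ has a \emph{normalized} representative, meaning one with $m\equiv1$. It follows that $\T$ is a connected torus of dimension $2n-6$, modeled on the space $U\subset\R^\sE$ of vectors with zero vertex sums and on the lattice $U\cap\Z^\sE$.

\begin{remark}
Suppose that a pattern has all $w_e\in(0,\pi)$. In each disk $D_f$, take the ideal hyperbolic triangle spanned by the vertices of $f$. The two triangles at $e$ are separated by a lune of angle $w_e$. Gluing the triangles and lunes gives a branched covering of the Riemann sphere with local degree $m_v$ at $v$, and hence a spherical metric with cone angles $2\pi m_v$. Conversely, a spherical metric on the sphere with such cone angles has trivial holonomy. So a pattern on it in the sense of \cite{Nie}, with triangular faces and smooth centers, develops to a pattern in our sense. Unlike \cite{Nie}, we allow disks larger than a hemisphere, as M\"obius invariance requires.
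\end{remark}

Let $\eta_e\in U\cap\Z^\sE$ be the exponent vector of the monomial \eqref{eqn_X}, that is, $\eta_e=1_{up}-1_{vp}+1_{vq}-1_{uq}$. Note that $\eta_e(e')=-\eta_{e'}(e)$.

\begin{lemma}\label{lemma_omega}
The vectors $\eta_e$ span $U$, and there is a unique symplectic form $\omega$ on $U$ with $\omega(\tau,\eta_e)=\tau_e$ for all $\tau\in U$ and $e\in\sE$.
\end{lemma}
\begin{proof}
Given $a\in\R^\sE$, write $a_{uv}=h_u+h_v$ on each face separately, which can be done in exactly one way. The equation $\langle\eta_e,a\rangle=0$ says that the two faces at $e$ give the same values of $h$ at the ends of $e$. By skew-symmetry, the kernel of $a\mapsto\sum a_e\eta_e$ is therefore $\{(h_u+h_v)_{uv}:h\in\R^\sV\}=U^\perp$. So this map induces a skew isomorphism $U^*\to U$, and its inverse defines $\omega$.
\end{proof}

\begin{definition}\label{def_signed}
Orient $\T$ by $\omega^{n-3}$ and $\mathcal P$ by its complex structure. If $\Arg$ is proper over a neighborhood of $t$, the \emph{signed number} of patterns with angles $2\pi t$ is the degree of $\Arg$ at $t$. At a regular value, this is the number of patterns counted with the sign of the Jacobian.
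\end{definition}

To see where $\Arg$ is proper, we use the compactification $\Mb_\sV$ of $\M_\sV$. The \emph{wall} of a split $S$ is
$$
W_S=\{t\in\T:\ell(S)-b(S)\text{ is an odd integer}\}=\big\{t\in\T:t(\sE(S))\in\tfrac{|S|-1}{2}+\Z\big\}.
$$
The function $X_e$ has no zeros or poles on $\M_\sV$, and its order along $\Delta_S$ is $\nu^S_e=\eta_e(\sE(S))$.

The faces with vertices in both $S$ and $S^c$ form disjoint closed strips. We say that such a face has \emph{type 1} if two of its vertices lie in $S$, and \emph{type 2} otherwise. By \eqref{eqn_X}, $\nu^S_e=\pm1$ if $e\in\pa S$ lies between faces of different types, and $\nu^S_e=0$ for all other edges. A split is a \emph{bond} if both of its parts span connected subgraphs. Equivalently, it has only one strip.

\begin{lemma}\label{lemma_strip}
We have $\nu^S\neq0$ if and only if both $S$ and $S^c$ contain an edge. In this case $W_S$ is a hypersurface. Moreover, if a sequence in $\M_\sV$ converges to a point of $\Delta_S$, then the limit points of its image under $\Arg$ lie on the wall of some bond, which is $S$ itself if $S$ is a bond.
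\end{lemma}
\begin{proof}
A strip whose faces all have the same type is the star of a vertex. If all strips are of this kind, their central vertices are pairwise non-adjacent and make up $S$ or $S^c$. Otherwise some strip contains both types, so $\nu^S\neq0$ and both parts contain an edge. In this case the function $t(\sE(S))$ is non-constant along some $\eta_e$, so $W_S$ is a hypersurface.

The core curve of a strip containing both types divides $\sV$ into a bond $\{A,A^c\}$. Choose the names so that the vertices of the strip in $A$ belong to $S$ and those in $A^c$ belong to $S^c$. The subcomplex spanned by $A$ has Euler characteristic $1$, so multiplying the expressions \eqref{eqn_X} gives
$$
\prod_{e\in\sE(A)}X_e=(-1)^{|A|-1}\prod_{(u,v,p)}\frac{z_u-z_p}{z_v-z_p},
$$
where $(u,v,p)$ runs over the faces with $u,v\in A$ and $p\in A^c$. Along the given sequence, we can normalize so that the points of $S$ tend to $0$ while those of $S^c$ tend to finite nonzero limits. Each fraction then tends to $1$, so the limit points lie on $W_A$.
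\end{proof}

\begin{proposition}\label{prop_proper}
The map $\Arg$ is proper over the complement of the walls of bonds.
\end{proposition}
\begin{proof}
Take a sequence in $\mathcal P$ whose angles converge to a point off these walls. After a small perturbation and passage to a subsequence, it lies in $\M_\sV$ and converges to some $x\in\Mb_\sV$. By Lemma \ref{lemma_strip}, $\nu^S=0$ for every $\Delta_S$ containing $x$. So all the $X_e$ converge in $\C^*$. Fix the positions of the vertices of one face. Crossing the edges one at a time, we see from \eqref{eqn_X} that all the $z_v$ converge and that adjacent vertices have distinct limits.
\end{proof}

\section{A line bundle on the space of stable curves}\label{sec_3}
In this section $\sV$ is any set of $n\geq3$ elements. We recall the following facts (see \cite{Keel}). The divisors $\Delta_S$ have simple normal crossings, and
$$
\Delta_S\cong\Mb_{S\cup\{*\}}\times\Mb_{S^c\cup\{*\}}.
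$$
Two of them meet if and only if the splits are \emph{compatible}, meaning that a part of one is contained in a part of the other. The intersections with $\Delta_S$ are exactly the boundary divisors of its two factors.

A \emph{datum} $(m,\ell)$ consists of a function $m:\sV\to\Z$ with $\sum(m_v-1)$ even and a real function $\ell$ on the set of splits. Put $b_v=m_v-1$ and $b(S)=\sum_{v\in S}b_v$. Choose integers $\beta_{uv}$, indexed by the pairs in $\sV$, whose vertex sums are the $b_v$. Define
\begin{equation}\label{eqn_L}
L(m,\ell)=\cO\Big(\sum_S\Big\lfloor\frac{\ell(S)-\beta(\pa S)-1}{2}\Big\rfloor\Delta_S\Big),\qquad\chi(m,\ell)=\chi\big(\Mb_\sV,L(m,\ell)\big),
\end{equation}
where $\pa S$ refers to the complete graph. The bundle does not depend on $\beta$. Indeed, if an integer vector $\tau$ has zero vertex sums, then $\prod(z_u-z_v)^{\tau_{uv}}$ is a function on $\M_\sV$ with order $-\tau(\pa S)/2$ along $\Delta_S$. For $n=3$ we have $\chi(m,\ell)=1$.

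\begin{lemma}\label{lemma_restrict}
Suppose that $\ell(S)=k$ is an integer with $k-b(S)$ odd. Define data on $S\cup\{*\}$ and on $S^c\cup\{*\}$ by restricting $m$ and $\ell$ and putting $m_*=k$. Then $L(m,\ell)|_{\Delta_S}$ is the exterior product of the line bundles of these two data.
\end{lemma}
\begin{proof}
We have $\beta(\pa S)\equiv b(S)$ modulo $2$. Adding an alternating $4$-cycle with two vertices in each part changes $\beta(\pa S)$ by $\pm2$, so we may assume that $\beta(\pa S)=k-1$. Then $\Delta_S$ does not occur in \eqref{eqn_L}, and we can restrict the divisor term by term. Merging $S^c$ or $S$ into one vertex turns $\beta$ into an admissible choice for each of the two data, and the coefficients agree.
\end{proof}

\begin{lemma}\label{lemma_Kapranov}
Fix $c\in\sV$. Suppose that $b(S)+1\leq\ell(S)<b(S)+2|S|-1$ for every split $S$, written so that $c\notin S$. Then
$$
\chi(m,\ell)=\chi\big(\mathbb P^{n-3},\cO(j)\big),\qquad\text{where }j=\tfrac12\big(b(\sV\setminus c)-b_c\big).
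$$
\end{lemma}
\begin{proof}
Put $z_c=\infty$. By Kapranov's construction (\cite{Kapranov}, see also \cite[\S6.2]{Hassett}), $\Mb_\sV$ is obtained from $\mathbb P^{n-3}=\mathbb P(\C^{\sV\setminus c}/\C)$ by blowing up, in order of increasing dimension, the strict transforms of the linear spaces on which the $z_v$ with $v\in S$ coincide. Such a space has codimension $|S|-1$ and gives the divisor $\Delta_S$. No center is contained in an earlier exceptional divisor.

The hyperplane $z_u=z_v$ pulls back to $\sum_{S\ni u,v}\Delta_S$. Since $\beta(\pa S)=b(S)-2\sum_{\{u,v\}\subset S}\beta_{uv}$, it follows that $L(m,\ell)$ is the pullback of $\cO(j)$ twisted by
$$
\sum_{S\not\ni c}\Big\lfloor\frac{\ell(S)-b(S)-1}{2}\Big\rfloor\Delta_S .
$$
By hypothesis, the coefficient of $\Delta_S$ lies between $0$ and $|S|-2$. On the blow-up of a smooth center of codimension $r$, twisting a pullback by $i$ times the exceptional divisor does not change its cohomology if $0\leq i\leq r-1$. Apply this to each blow-up in turn.
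\end{proof}

A \emph{pair weight} is a weight $t$ on the complete graph on $\sV$. It defines a datum, whose Euler characteristic we denote by $\chi(t)$. This number is unchanged if an integer vector is added to $t$, since the same vector can be added to $\beta$. For a pair weight, the hypothesis of Lemma \ref{lemma_Kapranov} follows from
\begin{equation}\label{eqn_small}
|t(\sE(S))|<\tfrac{|S|-1}{2}\quad\text{for all splits $S\not\ni c$},
\end{equation}
and we have $j=t(\sE(\sV\setminus c))-\frac{n-2}{2}$.

Call a pair weight \emph{generic} if it lies on no wall. In the complete graph, the walls of distinct splits $S$ and $S'$ are not parallel. To see this, choose four points that $S$ divides into two pairs and that $S'$ does not divide in the same way, and test on vectors supported on these points. Thus a general path of pair weights crosses the walls one at a time.

Suppose that such a path crosses the wall of $S$ at $t$, with $\ell(S)$ increasing. The line bundle gets twisted by $\Delta_S$. By Lemma \ref{lemma_restrict} and the exact sequence $0\to L(-\Delta_S)\to L\to L|_{\Delta_S}\to0$,
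\begin{equation}\label{eqn_jump}
\chi\ \text{ increases by }\ \chi(t/S^c)\,\chi(t/S).
\end{equation}
Here $t/S$ is the generic pair weight obtained by merging $S$ into one vertex and adding the weights of parallel edges.

\begin{lemma}\label{lemma_cut}
Let $n\geq4$ and $\sV=A_1\sqcup A_2\sqcup\{c\}$, with $A_1$ and $A_2$ nonempty. If $t$ is a generic pair weight with $\sum_{p\in A_1,\,q\in A_2}|t_{pq}|<\frac12$, then $\chi(t)=0$.
\end{lemma}
\begin{proof}
We argue by induction on $n$. The pairs inside $A_1\cup\{c\}$ and those inside $A_2\cup\{c\}$ form a connected graph containing a triangle. So we can normalize $t$ without changing the entries in the hypothesis. The normalized pair weights satisfying the inequality form a convex open set, and we first show that $\chi$ does not jump in it. Consider a wall crossing for a split $S\not\ni c$.

Suppose that $S$ meets both $A_1$ and $A_2$. If $S=\{p,q\}$, then $\ell(S)=2-2t_{pq}\in(1,3)$, so we are not on the wall. Hence $|S|\geq3$, and $\chi(t/S^c)=0$ by induction.

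Suppose instead that $S\subset A_1$, say. If $|S^c|=2$, then $S^c=\{q,c\}$ and $A_2=\{q\}$. This gives $|t_{qc}-1|<\frac12$ and $\ell(S)\in(-1,1)$, so again we are not on the wall. Hence $|S^c|\geq3$, and $\chi(t/S)=0$ by induction.

By \eqref{eqn_jump}, $\chi$ takes a single value on the generic pair weights satisfying the hypothesis. We compute it first when $A_2=\{p\}$. Choose a path through the $n-2$ vertices of $A_1$ and give each of its edges the weight $\frac{n-4}{2(n-3)}$. Give weight $0$ to all other pairs not containing $c$, and choose the $t_{uc}$ so that $m_u=0$ for $u\neq c$. This is a pair weight satisfying \eqref{eqn_small}, with $j=-1$. By Lemma \ref{lemma_Kapranov}, $\chi=0$ near it.

In general, we may assume that $|A_1|\geq2$, and we pick $p\in A_2$. Take $t=0$ if $n$ is even. If $n$ is odd, take $t=\frac12$ on a triangle in $A_1\cup\{c\}$ and $t=0$ elsewhere. Nearby generic pair weights satisfy the hypothesis both for the given partition and for the one with $A_2=\{p\}$. So the value is $0$.
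\end{proof}

\begin{remark}
For a normalized weight, $L_w$ is obtained from the real divisor $\sum_S(\frac12\ell(S)-1)\Delta_S$ by rounding each coefficient to the nearest integer. The class of this real divisor does not depend on the weight. For the constant pair weight $\frac1{n-1}$, it is half of the usual expression for the canonical class. So $L_w$ can be viewed as an approximate square root of the canonical bundle, twisted by a flat bundle with monodromy $e^{iw_e}$.
\end{remark}

\section{Proof of Theorem \ref{thm_main}}\label{sec_4}
We return to the triangulation $\sG$. We first turn the two sides of the formula into functions on $\T$, each locally constant off a hypersurface.

Let $\Mt$ be the real oriented blow-up of $\Mb_\sV$ along its boundary divisors. It is a compact oriented manifold with corners, with interior $\M_\sV$. Its open boundary faces $F_S$ are circle bundles over $\M_{S\cup\{*\}}\times\M_{S^c\cup\{*\}}$. Locally each $X_e$ is a monomial in the boundary coordinates times a unit, so $\Arg$ extends to a smooth semi-algebraic map $\Mt\to\T$. Let $N_\sG(t)$ be its degree at a point $t\notin\Arg(\pa\Mt)$.

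A weight $t$ on $\sG$ defines a pair weight $t^\flat$, by adding the weights of parallel edges and giving weight $0$ to non-adjacent pairs. Near $t^\flat$, the function $\chi$ does not jump across the wall of a split $S$ that is not a bond. Indeed, suppose that $S$ is disconnected. If $|S|=2$, the wall is not near $t^\flat$. If $|S|\geq3$, then $\chi(\,\cdot\,/S^c)=0$ by Lemma \ref{lemma_cut}. So if $t$ lies on no wall of a bond, $\chi$ takes a single value on the generic pair weights near $t^\flat$. We denote this value by $\chi_\sG(t)$.

Now fix a bond $S$ and write $\nu=\nu^S$. Contract $S^c$ to a vertex $*$ and collapse each face of type 2 to an edge. This gives a triangulation $\sG_1$ with vertex set $S\cup\{*\}$. Exchanging the roles of $S$ and $S^c$ gives $\sG_2$. Adding the weights of edges that become identified defines a map
$$
\kappa:W_S\to\T_1\times\T_2 .
$$
Its linear part, also denoted by $\kappa$, is defined on $U_0=\{\tau\in U:\tau(\pa S)=0\}$.

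\begin{lemma}\label{lemma_collapse}
\begin{enumerate}[label=(\roman*)]
\item The map $\kappa$ is onto, and each fiber is a single free orbit of the circle $\R\nu/\Z\nu$.
\item On $F_S$ we have $\kappa\circ\Arg=\Arg_1\times\Arg_2$. Each circle of $F_S$ is mapped bijectively onto a fiber of $\kappa$, in the direction of $\nu$.
\item If $\tau\in U$ and $\tau(\pa S)>0$, then $\tau$ and $\nu$, followed by a lift of a positive basis of $U_1\times U_2$, form a positive basis of $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Since $\eta_e(\sE(S))=\pm1$ for some $e$, the wall $W_S$ is connected, so it is a translate of $U_0/(U_0\cap\Z^\sE)$. Let $e_1,\dots,e_r$ be the edges of $\pa S$ in their cyclic order along the strip. For $\tau\in U_0$, write $\tau(e_i)=\sigma_i-\sigma_{i-1}$, where $\sigma_i$ is attached to the face between $e_i$ and $e_{i+1}$.

The $U_1$-component of $\kappa\tau$ records $\tau$ on $\sE(S)$, together with the values of $\sigma$ on the faces of type 1 up to a constant. The $U_2$-component does the same for $\sE(S^c)$ and type 2. Hence $\kappa$ is onto, on real vectors and on integer vectors alike. Its kernel is spanned by the vector for which $\sigma$ is the indicator function of type 1. This vector is $\pm\nu$, and it is primitive.

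(ii) For an edge $a$ of $\sG_1$, let $Y_a$ be the product of the $X_e$ over the edges $e$ mapped to $a$, and let $\xi_a=\sum_{e\mapsto a}\eta_e$ be its exponent vector. We claim that
\begin{equation}\label{eqn_claim}
Y_a|_{\Delta_S}=X_a\qquad\text{and}\qquad\kappa\xi_a=(\eta_a,0).
\end{equation}
For $a\in\sE(S)$ this is immediate from \eqref{eqn_X}. Otherwise $a=p*$ comes from consecutive edges $pq_1,\dots,pq_k$ with $q_j\in S^c$, preceded by an edge $pu$ and followed by an edge $pu'$ with $u,u'\in S$. The product telescopes to
$$
Y_a=\frac{(z_p-z_{u'})(z_{q_1}-z_u)}{(z_p-z_u)(z_{u'}-z_{q_k})}\cdot\frac{z_p-z_{q_k}}{z_p-z_{q_1}} .
$$
Replacing $q_1$ and $q_k$ by $*$ gives $X_a$, with exponent vector $\eta_a$. In $\sG_2$, the edges $pu$ and $pu'$ disappear, $uq_1$ is identified with $pq_1$, and $u'q_k$ is identified with $pq_k$, so the exponents cancel. This proves \eqref{eqn_claim}.

The same holds for $\sG_2$, and together with Lemma \ref{lemma_strip} this gives the first assertion. Rotating the normal direction to $\Delta_S$ by $x$ turns adds $x\nu$ to $\Arg$, which gives the second.

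(iii) By skew-symmetry, $\nu=-\sum_{e\in\sE(S)}\eta_e$. So for all $\tau\in U$,
$$
\omega(\tau,\nu)=-\tau(\sE(S))=\tfrac12\tau(\pa S).
$$
For $\tau\in U_0$, \eqref{eqn_claim} gives $\omega(\tau,\xi_a)=(\kappa\tau)_a=(\omega_1+\omega_2)(\kappa\tau,\kappa\xi_a)$. The vectors $\xi_a$ for $\sG_1$ and $\sG_2$, together with $\nu$, span $U_0$. Hence $\omega|_{U_0}=\kappa^*(\omega_1+\omega_2)$, and the statement follows.
\end{proof}

\begin{proposition}\label{prop_equal}
We have $N_\sG=\chi_\sG$ wherever both are defined.
\end{proposition}
\begin{proof}
We argue by induction on $n$. For $n=3$, both sides equal $1$. Let $n\geq4$.

The corners of $\Mt$ have dimension at most $2n-8$. The image of $F_S$ also has dimension at most $2n-8$ if $S$ is not a bond. To see this, suppose that $S$ is disconnected. A point of $F_S$ consists of a configuration for $S^c\cup\{*\}$ and a configuration of $S$ in $\C$ modulo translations and positive dilations. The map $\Arg$ depends on the latter only through the directions of the edges in $\sE(S)$. These do not change when we translate one component of $S$, so $\Arg|_{F_S}$ has fibers of positive dimension.

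The faces of bonds are mapped into their walls. We can therefore join any two points where both functions are defined by a path with the following properties:
\begin{itemize}
\item it avoids the images of the corners and of the faces of non-bonds;
\item it crosses the walls of bonds transversally;
\item at a crossing point $t\in W_S$, both components of $\kappa(t)=(t_1,t_2)$ are regular values at which $N_{\sG_i}$ and $\chi_{\sG_i}$ are defined.
\end{itemize}
The last property can be achieved because $\kappa$ is a submersion. Several bonds may have a wall through the same crossing point. For each of them, put $\epsilon_S=1$ if $\ell(S)$ increases along the path, and $\epsilon_S=-1$ if it decreases.

At such a point, the degree $N_\sG$ jumps by the signed number of preimages of $t$ in $\pa\Mt$. A preimage counts positively if the following holds: whenever the inward normal followed by a basis of the face is positive, so is the direction of the path followed by the image of that basis. On $F_S$, we can take as basis the direction of the circle followed by a positive basis of $\M_{S\cup\{*\}}\times\M_{S^c\cup\{*\}}$. By Lemma \ref{lemma_collapse}, the jump is thus
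$$
\sum_S\epsilon_S\,N_{\sG_1}(t_1)\,N_{\sG_2}(t_2).
$$

To find the jump of $\chi_\sG$, replace a short piece of the path by a nearby general segment of pair weights. It crosses the wall of each of these bonds once, and the other walls that it crosses do not contribute. By \eqref{eqn_jump}, the jump is
$$
\sum_S\epsilon_S\,\chi_{\sG_1}(t_1)\,\chi_{\sG_2}(t_2).
$$
The two jumps agree by induction, so $N_\sG-\chi_\sG$ is constant.

To find the constant, choose a face $f$ and a vertex $p$ not on $f$. Let $t=0$ if $n$ is even. If $n$ is odd, let $t=\frac12$ on the edges of $f$ and $t=0$ elsewhere. Near this weight we have $\chi_\sG=0$, by Lemma \ref{lemma_cut} with $A_2=\{p\}$. On the other hand, no pattern has $\sum_{e\ni p}|w_e|<\pi$. Otherwise, by \eqref{eqn_link} at $p$, the nonzero numbers $d_j$ would lie in an open half-plane, whereas their sum is $0$. So $N_\sG=0$ near this weight as well.
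\end{proof}

We now deduce Theorem \ref{thm_main}. Let $t=w/2\pi$ be normalized and non-resonant. By Lemma \ref{lemma_strip} this holds almost everywhere, and it implies that $t$ lies on no wall of a bond. By Proposition \ref{prop_proper}, $\Arg:\mathcal P\to\T$ is proper near $t$. Its degree can be computed at a nearby point outside the images of $\mathcal P\setminus\M_\sV$ and $\pa\Mt$. So it equals $\chi_\sG(t)$ by Proposition \ref{prop_equal}.

It remains to compare $\chi_\sG(t)$ with $\chi(t^\flat)=\chi(\Mb_\sV,L_w)$. If $t^\flat$ lies on the wall of a split, then by non-resonance one part $S$ of that split contains no edge. Perturb $t^\flat$ by making it slightly negative on all non-adjacent pairs and correcting the vertex sums on the edges of $\sG$. For each such $S$, this strictly increases $\ell(S)=|S|-2\sum_{\{u,v\}\subset S}t_{uv}$. The perturbed pair weight is therefore generic and has the same line bundle as $t^\flat$. Hence $\chi_\sG(t)=\chi(t^\flat)$. The last assertion of the theorem follows from Sard's theorem. \qed

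\medskip
Corollary \ref{cor_nonconvex} follows at once. Its hypothesis gives \eqref{eqn_small} for any $c$, and $j=0$ because $m\equiv1$. So Lemma \ref{lemma_Kapranov} yields $N(w)=\chi(\mathbb P^{n-3},\cO)=1$.

\section{Proof of Theorem \ref{thm_cone}}\label{sec_5}
Extend the function $\ell$ of a datum to all subsets by putting $\ell(\emptyset)=\ell(\sV)=0$ and $\ell(\{v\})=\ell(\sV\setminus v)=m_v$. Call the datum \emph{submodular} if $m\geq1$ and
$$
\ell(A)+\ell(A')\geq\ell(A\cup A')+\ell(A\cap A')\quad\text{for all }A,A'\subset\sV .
$$
Since $\ell(A)=\ell(A^c)$, we then also have $\ell(A)+\ell(A')\geq\ell(A\setminus A')+\ell(A'\setminus A)$. The datum of a non-negative weight with $m\geq1$ is submodular. By Theorem \ref{thm_main} and the integer periodicity of $\chi(t)$, our task is to compute $\chi(m,\ell)$ for such a datum. We first remove the vertices that are not cone points.

\begin{lemma}\label{lemma_forget}
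Let $(m,\ell)$ be submodular, with $n\geq4$ and $m_q=1$. If $\ell(\{p,q\})<m_p$ for some $p\neq q$, then $\chi(m,\ell)=0$. Otherwise $\ell'(S)=\min\{\ell(S),\ell(S\cup q)\}$ defines a submodular datum on $\sV\setminus q$ with the same Euler characteristic.
\end{lemma}
\begin{proof}
Partial minimization preserves submodularity, so only the Euler characteristics need discussion. Choose $\beta$ to vanish at $q$, and let $a(S)=\lfloor(\ell(S)-\beta(\pa S)-1)/2\rfloor$. Note that $a(\{p\})=0$.

Let $S$ be a nonempty proper subset of $\sV\setminus q$. We have $|\ell(S\cup q)-\ell(S)|\leq m_q=1$, so $|a(S\cup q)-a(S)|\leq1$. Say that $S$ is \emph{attracting} if $a(S\cup q)<a(S)$. Thus $\{p\}$ is attracting if and only if $\ell(\{p,q\})<m_p$. Two disjoint sets cannot both be attracting, because
$$
\ell(S\cup q)+\ell(S'\cup q)\geq\ell(S)+\ell(S')\quad\text{for disjoint }S,S'.
$$

The forgetful map $\pi:\Mb_\sV\to\Mb_{\sV\setminus q}$ is the universal curve. Its sections are the divisors $\Delta_{\{p,q\}}$, and $\pi^*\Delta_S=\Delta_S+\Delta_{S\cup q}$. Let $L'$ be the bundle defined by the values of $\ell'$ on splits. Then
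$$
L(m,\ell)=\pi^*L'\otimes\cO\Big(\sum_S\Delta_S-\sum_p\Delta_{\{p,q\}}\Big),
$$
where $S$ runs over the attracting parts of splits of $\sV\setminus q$, and $p$ over the attracting points. There is at most one such $p$.

Consider a fiber $C$ of $\pi$, which is a tree of rational curves. The attracting sides of its nodes are subtrees that meet pairwise, so they share a component $C_0$. If $p$ is attracting, we can take for $C_0$ the component carrying $p$. A node with an attracting side contributes degree $+1$ to its branch toward $C_0$ and degree $-1$ to its other branch. An attracting point contributes degree $-1$ to $C_0$.

Now prune the tree toward $C_0$. Removing a leaf of degree $0$ does not change the cohomology. Neither does removing a leaf of degree $-1$, provided that we lower the degree of its neighbor by $1$. We end with $C_0$, of degree $-1$ if there is an attracting point and of degree $0$ otherwise.

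In the first case all fibers are acyclic, so $\chi(m,\ell)=0$. In the second case every fiber has $h^0=1$ and $h^1=0$, and the canonical section of $\cO(\sum\Delta_S)$ does not vanish identically on $C_0$. Hence $\pi_*L(m,\ell)=L'$ and $R^1\pi_*L(m,\ell)=0$.
\end{proof}

Apply Lemma \ref{lemma_forget} to the vertices outside $B$, one at a time. Its first alternative occurs at some stage if and only if the minimization pushes the value of $\ell$ at some remaining vertex $p$ below $m_p$. This happens exactly when there is a set $S$ as in part (i) of the theorem. If it never happens, we end with the submodular datum $(m,\lambda)$ on $B$. This proves parts (i) and (ii).

Part (iii) is the second statement of the following proposition. Call a datum \emph{balanced} if $b_v\leq b(\sV\setminus v)$ for all $v$. Given a trivalent tree with leaves $\sV$, let $I(m,\ell)$ be the number of labelings as in Theorem \ref{thm_cone}, with $\ell$ in place of $\lambda$.

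\begin{proposition}\label{prop_final}
Let $(m,\ell)$ be submodular.
\begin{enumerate}[label=(\alph*)]
\item If it is not balanced, then $\chi(m,\ell)=0$.
\item If every short split is cut out by an edge of the tree, then $\chi(m,\ell)=I(m,\ell)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $n$ and, for fixed $n$, on $\sum m_v$. For $n=3$, submodularity and parity give the strict triangle inequalities for $m$. So the datum is balanced and $\chi=I=1$. Let $n\geq4$.

Write $m(S)=\sum_{v\in S}m_v$ and $\mu(S)=\min\{m(S),m(S^c)\}$. Then $0\leq\ell\leq\mu$, and $(m,\mu)$ is submodular. Consider the increasing path of submodular data $\ell_s=(1-s)\ell+s\mu$ for $0\leq s\leq1$. The function $\chi(m,\ell_s)$ is a right-continuous step function of $s$.

For $s>0$, let $\mathcal A$ be the set of splits such that $\ell_s(S)>\ell(S)$ and $k_S:=\ell_s(S)$ is an integer with $k_S-b(S)$ odd. Just before time $s$, the line bundle is $L(m,\ell_s)(-\sum_{S\in\mathcal A}\Delta_S)$. By the Koszul resolution, the left limit of $\chi$ at $s$ is
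\begin{equation}\label{eqn_Koszul}
\sum_{\mathcal N\subset\mathcal A}(-1)^{|\mathcal N|}\chi\Big(\bigcap_{S\in\mathcal N}\Delta_S,\ L(m,\ell_s)\Big).
\end{equation}
Only sets $\mathcal N$ of pairwise compatible splits contribute. By Lemma \ref{lemma_restrict}, the term of such a set is, up to sign, the product of the Euler characteristics of $|\mathcal N|+1$ submodular data, which we call its \emph{pieces}. Suppose that all the pieces are balanced. Summing their inequalities, starting from the outermost pieces, shows that
\begin{equation}\label{eqn_bal}
(m,\ell)\text{ is balanced, and }k_S\leq1+\min\{b(S),b(S^c)\}\text{ for all }S\in\mathcal N .
\end{equation}
For the same reason, an unbalanced datum has no labeling, and the labels of any labeling satisfy the bound in \eqref{eqn_bal}.

(a) Let $b_c>b(\sV\setminus c)$. By \eqref{eqn_bal} and induction, all terms of \eqref{eqn_Koszul} with $\mathcal N\neq\emptyset$ vanish. So $\chi(m,\ell)=\chi(m,\mu)$. Lemma \ref{lemma_Kapranov} applies to $\mu$ at the vertex $c$, and $j<0$. Moreover $j\geq-\frac{n-2}{2}\geq-(n-3)$, because $m_c\leq m(\sV\setminus c)$. Hence $\chi(m,\mu)=0$.

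(b) By (a), we may assume that the datum is balanced. We first show that $\chi-I$ is constant along the path. Let $\mathcal N\neq\emptyset$.

If $\mathcal N$ contains a split $S$ that does not come from the tree, then $S$ is not short, and $k_S>\ell(S)$ violates \eqref{eqn_bal}. So some piece is unbalanced, and the term of $\mathcal N$ vanishes.

Otherwise each piece inherits a subtree. If some piece is unbalanced, then both its Euler characteristic and its number of labelings vanish. If all are balanced, then by \eqref{eqn_bal} a split that is not short for $\ell$ is not short in its piece, so the induction hypothesis applies to the pieces. In both cases, the term of $\mathcal N$ is $(-1)^{|\mathcal N|}$ times the number of labelings for $\ell_s$ with label $k_S$ at each $S\in\mathcal N$.

By inclusion-exclusion, $I(m,\ell_s)$ therefore has the same jumps as $\chi(m,\ell_s)$. Thus
\begin{equation}\label{eqn_diff}
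\chi(m,\ell)-I(m,\ell)=\chi(m,\mu)-I(m,\mu).
\end{equation}
The datum $\mu$ has no short split. By the Clebsch--Gordan rule, $I(m,\mu)$ is then the dimension $I(m)$ of the space of invariants in $\bigotimes_v\mathrm{Sym}^{m_v-1}\C^2$, whatever the tree. It remains to prove that $\chi(m,\mu)=I(m)$.

Suppose first that $m_q=1$ for some $q$. Since the datum is balanced, $\mu(\{p,q\})\geq m_p$ for all $p\neq q$. Lemma \ref{lemma_forget} gives a datum on $\sV\setminus q$ with no short split, and we conclude by induction.

Suppose next that $m\geq2$ everywhere. Pick two vertices $p,q$, and a tree in which $\{p,q\}$ is cut out by an edge. Let $m'$ be obtained from $m$ by subtracting $1$ at $p$ and at $q$, and let $\mu'$ be the corresponding function. The datum $(m',\mu')$ is submodular, because $m$ is balanced and $n\geq4$. Define $\hat\ell(S)=\mu'(S)+1$ if $S$ separates $p$ from $q$, and $\hat\ell(S)=\mu'(S)$ otherwise. Then $(m,\hat\ell)$ is submodular, and no split other than $\{p,q\}$ can be short for it.

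Adding $1$ to $\beta_{pq}$ shows that $\chi(m,\hat\ell)=\chi(m',\mu')$, which equals $I(m')$ by induction. The labelings for $\hat\ell$ are those whose label at $\{p,q\}$ is at most $m_p+m_q-2$, and there are also $I(m')$ of them. So the left side of \eqref{eqn_diff} vanishes for $\hat\ell$, and $\chi(m,\mu)=I(m)$.
\end{proof}

\begin{remark}\label{remark_four}
Part (ii) of Theorem \ref{thm_cone} is easy to evaluate when there are few cone points, even if the short splits cross. Suppose that there are four cone points, each of angle $4\pi$, and let $\lambda_1,\lambda_2,\lambda_3$ be the values of $\lambda$ on their three splits. Then $\Mb_B=\mathbb P^1$, and in case (ii) we get
$$
N(w)=\sum_{i=1}^3\Big\lfloor\frac{\lambda_i-1}{2}\Big\rfloor-1 .
$$
If all $\lambda_i\geq3$, this equals $2$, which is the number of cubic rational functions with four generic critical points modulo postcomposition. It drops by $1$ for each $\lambda_i$ in $[1,3)$. For the tetrahedron with all $w_e=4\pi/3$, we have $\lambda_i=8/3$ and $N(w)=-1$. The only pattern in this case is the mirror image of the regular ideal tetrahedron.
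\end{remark}

\end{document}
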